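# On the computational limits of principal component analysis with general noise

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the recovery of a structured spike, for example a sparse one, from a large matrix whose noise has an arbitrary spectrum and unknown, uniformly oriented eigenvectors. This includes Gaussian sample covariance matrices with a general population bulk. We determine the best overlap with the spike that a subexponential-time algorithm can achieve. It depends on the noise only through the density of states and the spectral measure of the spike, and it is attained by orthogonal approximate message passing. In particular, for centred priors the outlier transition is the exact computational threshold.

The lower bound is conditional. It is proved by an average-case reduction from a hypothesis that contains no sharp constant: noisy single-index models with no linear or quadratic signal need exponential time when the sample size is linear in the dimension. The reduction rests on a Gaussian description of the bias of the non-outlier eigenvectors.

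## 1. Introduction

Let the columns of an $N\times n$ matrix be samples from a population with a distinguished direction $v$, the *spike*. Principal component analysis estimates $v$ from the top eigenvectors of the sample covariance matrix $Q$. Often more is known about $v$, for instance that most of its entries vanish. One then wants to know how much an efficient algorithm can gain from this knowledge, and whether it can recover $v$ when $Q$ has no outlier.

### 1.1. The white case

Suppose that $\Sigma=I+\theta\hat v\hat v^*$, where $\hat v=v/|v|$, and that $N/n\to\phi$. An outlier appears when $\theta>\sqrt\phi$ [2]. Bloemendal, Knowles, Yau and Yin [7, Theorem 2.20] found that a subcritical spike still biases the eigenvectors near the edge. Their overlaps with $\hat v$ are Gaussian with variance $N^{-1}(1+\theta)\phi/(\theta-\sqrt\phi)^2$. On the macroscopic scale, the variance at energy $\lambda$ is $F(\lambda)/N$, where
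$$F(\lambda)=\frac{(1+\theta)\phi}{(1+\theta)(\theta+\phi)-\theta\lambda}.$$
For sufficiently sparse $v$, exhaustive search recovers a subcritical spike [20]. No efficient method is known to do so.

### 1.2. Examples and outline of the model

We have two examples in mind. In both, $O$ is Haar distributed and unobserved, and $D$ is a deterministic diagonal matrix.

1. *General population bulk.* The data are $Y=n^{-1/2}\Sigma^{1/2}Z$, where $\Sigma=ODO^*+\theta\hat v\hat v^*$ and $Z$ has independent standard normal entries.
2. *Structured additive noise.* The data are $Y=ODO^*+\theta\hat v\hat v^*$.

We use only the symmetry that these examples share. No likelihood function is required.

### 1.3. Definition of model

Let $\pi$ be a compactly supported law with second moment one and at least three points in its support. The entries of $v\in\mathbb R^N$ are independent with law $\pi$. Let $R$ be uniform in $SO(N)$ subject to $Re_1=\hat v$, and let $Y_0$ be a random matrix independent of $(v,R)$. We allow two classes.

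- **(S)** $Y_0$ is symmetric and $Y=Q=RY_0R^*$. We let $W$ be a GOE matrix with off-diagonal variance $1/N$.
- **(R)** $Y_0$ is $N\times n$ with $n\asymp N$. We set $Y=RY_0R'$, with $R'$ an independent Haar element of $O(n)$, and $Q=YY^*$. We let $W$ have independent $\mathcal N(0,1/N)$ entries.

We assume that $\|Y_0\|\le C$ with probability tending to one. Denoting by $(\lambda_i,u_i)$ the eigenpairs of $Q$, we also assume that, weakly in probability,
$$\frac1N\sum_i\delta_{\lambda_i}\to\mu,\qquad \sum_i\langle u_i,\hat v\rangle^2\delta_{\lambda_i}\to\nu=F\mu+\nu_s,\qquad F\ge c. \tag{1.1}$$
Here $\mu,\nu$ are deterministic and $\nu_s\perp\mu$. Outliers contribute to $\nu_s$.

For $\sigma,h\ge0$ the *observation* is
$$\bigl(Y+\sigma W,\ \ hv+\sqrt h\,g\bigr), \tag{1.2}$$
with $W$ and the standard normal vector $g$ independent of everything else. Both parameters should be thought of as arbitrarily small. The side information lets an iteration start, and the extra noise prevents the use of exact eigenvalue locations. For sample covariance matrices we can take $\sigma=0$.

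### 1.4. Sketch of the behaviour of efficient estimators

In the eigenbasis of $Q$ the spike behaves like a Gaussian vector with variance profile $F$. In the standard basis it has independent entries with law $\pi$. An algorithm can denoise in the two bases alternately. This leads to the functions
$$e_\pi(\gamma)=\mathbb E\,\mathrm{Var}(V\mid\gamma V+\sqrt\gamma\,G),\qquad e_F(\tau)=\int\frac{F}{1+\tau F}\,d\mu,$$
where $V\sim\pi$ and $G\sim\mathcal N(0,1)$ are independent. Set
$$\Phi_\pi(\gamma)=\frac1{e_\pi(\gamma)}-1-\gamma,\qquad \Phi_F(\tau)=\frac1{e_F(\tau)}-1-\tau.$$
These are continuous, nonnegative and nondecreasing (Lemma 3.1). The iteration $\gamma\mapsto\Phi_F(\Phi_\pi(\gamma))$ stops at
$$\gamma_*=\inf\{\gamma\ge0:\Phi_F(\Phi_\pi(\gamma))<\gamma\},$$
and we define $q_*=1-e_\pi(\gamma_*)$, with $q_*=1$ if $\gamma_*=\infty$.

### 1.5. Summary of previous related results

For white noise, approximate message passing (AMP) is conjectured to be optimal among efficient algorithms [20]. This has been proved within first-order methods [10], and within polynomials of constant [23] and growing degree [16, 21]. Reductions from planted clique [5, 9] apply to all efficient algorithms, but they give rates and not the constant in the outlier transition.

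For Example 2, Barbier, Camilli, Mondelli and Sáenz [4] showed that the natural extension of AMP is suboptimal. Dudeja, Liu and Ma [15] derived the optimal orthogonal AMP (OAMP) and proved that it is best within a class of iterative methods. They proposed it as the candidate for the optimal efficient estimator. In that example, with a Hölder continuous noise density, (1.1) holds by [15, Lemma 1], and $\gamma_*$ is their state evolution fixed point in the variable $\omega=\gamma/(1+\gamma)$. Rectangular additive models are treated in [11].

### 1.6. Overview of results

We prove, under Hypothesis 2.1 below, that no subexponential-time algorithm beats $q_*$. An algorithm that did could be used to learn a certain single-index model. The proof has four steps.

1. The law of the data depends, up to a negligible error, only on the eigenvalues and on $\nu$ (Section 3).
2. What message passing learns can be simulated from independent scalar channels. There remains a rotation that links two centred vectors and satisfies a strict stability condition (Section 4).
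3. Given such a rotation, the unexplained part of the spike is approximately Gaussian, with a bounded covariance (Section 5).
4. A matrix of single-index samples can be rotated so that its hidden vector plays the role of this Gaussian vector (Section 6).

Several ingredients are borrowed. Planting a vector in a spectral subspace goes back to Bandeira, Kunisky and Wein [3]. Step 1 adapts the proof of the Weyl–von Neumann theorem. Step 2 runs the conditioning technique of [8, 24] backwards. Rejection sampling between single-index and non-Gaussian component models appears in [13]. Theorem 2.4 is the known OAMP analysis [15, 24], which we include in the generality needed here.

**Conventions.** Constants $c,C$ do not depend on $N$. For vectors, $a\approx b$ means $|a-b|=o(\sqrt N)$ in probability. For matrices, $A\approx B$ means $\|A-B\|_{\mathrm F}\to0$ in probability, in the unnormalized Frobenius norm. Algorithms are randomized and use real arithmetic. They may use advice depending on the dimension, and may evaluate fixed functions and sample fixed distributions.

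## 2. Results

### 2.1. The hardness hypothesis

A *channel* produces a random label $\mathsf y$ from a real input $Z$. We call it *quiet* if, for standard normal $Z$,
$$\mathbb E[Z\mid\mathsf y]=0,\qquad\mathbb E[Z^2\mid\mathsf y]=1.$$
This says that the generative exponent of [13] is at least three. Fix $\rho\in(0,1)$, and let $w$ be uniform on the unit sphere of $\mathbb R^d$. A *sample* is a pair $(\xi,\mathsf y)$, where $\xi\sim\mathcal N(0,I_d)$ and the channel has input $\rho\langle\xi,w\rangle+\sqrt{1-\rho^2}\,G$.

**Hypothesis 2.1.** *For every quiet channel, every $\rho\in(0,1)$ and all $C,\varepsilon>0$ there is $c>0$ such that the following holds. An algorithm with running time $e^{cd}$ that is given $Cd$ samples returns, for all large $d$, a unit vector $u$ with $\mathbb P(|\langle u,w\rangle|\ge\varepsilon)<\varepsilon$.*

Statistical query and low-degree lower bounds indicate that polynomial-time algorithms need at least of order $d^{3/2}$ samples [13]; see also [27]. The exponential form is the prediction of the usual correspondence between degree and running time [14]. The noise $\rho<1$ is there to exclude lattice methods.

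### 2.2. The optimal overlap

The reduction itself is unconditional.

**Theorem 2.2 (Reduction).** *Fix a model as in Section 1.3 and $\varepsilon>0$. There are a quiet channel, $\rho\in(0,1)$ and positive constants $h,\delta,C,\varepsilon'$ with the following property for all $\sigma,c>0$.*

*Suppose that, for infinitely many $N$, an algorithm with running time $T$ computes from (1.2) a unit vector $u$ satisfying*
$$\mathbb P\bigl(\langle u,v\rangle^2\ge(q_*+\varepsilon)N\bigr)\ge\varepsilon. \tag{2.1}$$
*Then, for infinitely many $d=\lfloor\delta N\rfloor$, an algorithm with running time $e^{cN}T$ computes from $Cd$ samples a unit vector $\hat w$ with $\mathbb P(|\langle\hat w,w\rangle|\ge\varepsilon')\ge\varepsilon'$.*

The single-index model does not depend on $c$, so the next statement follows at once.

**Theorem 2.3 (Lower bound).** *Assume Hypothesis 2.1. For every $\varepsilon>0$ there is $h>0$ such that, for every $\sigma>0$ and some $c>0$, no algorithm with running time $e^{cN}$ satisfies (2.1) for infinitely many $N$.*

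**Theorem 2.4 (Attainability).** *For all $\varepsilon,h>0$ and all small enough $\sigma\ge0$, a polynomial-time algorithm computes from (1.2) a unit vector $u$ such that $\langle u,v\rangle^2\ge(q_*-\varepsilon)N$ with probability tending to one.*

Thus $q_*$ is the optimal efficient overlap in the limit of vanishing $\sigma$ and $h$.

### 2.3. Sample covariance matrices

**Theorem 2.5.** *Let $\Sigma$ be a matrix of class (S) with $c\le\Sigma\le C$, whose two measures in (1.1) converge to deterministic limits $\mu_\Sigma,\nu_\Sigma$. Let $Y=n^{-1/2}\Sigma^{1/2}Z$, with $Z$ an independent standard Gaussian matrix and $N/n\to\phi\in(0,\infty)$. Then $Y$ is of class (R), it satisfies (1.1), and Theorems 2.3 and 2.4 hold with $\sigma=0$.*

**Remark 2.6 (The outlier transition).** Let $\pi$ be centred, so that $\Phi_\pi(\gamma)=O(\gamma^2)$. If $\nu_s=0$ and $\int F^2d\mu<\infty$, then $\Phi_F(\tau)=O(\tau)$ and hence $q_*=0$. If $\nu_s\ne0$, then $\Phi_F(0)>0$ and hence $q_*>0$. In the white case with $\theta>0$, the first alternative holds for $\theta<\sqrt\phi$ and the second for $\theta>\sqrt\phi$. Under Hypothesis 2.1, no fixed degree of sparsity moves the threshold.

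**Remark 2.7 (Scope).** We do not prove Hypothesis 2.1, and we use its exponential form. Two-point priors are excluded because of Lemma 4.2. The samples in Theorem 2.5 are Gaussian; with other entry distributions, entrywise transformations can improve on the spectrum.

## 3. Preliminaries

### 3.1. Scalar channels

**Lemma 3.1.** *Let $V$ have bounded conditional variance $s$ given some information, and let $e=\mathbb Es>0$. Let $e'$ be the mean square error after also observing $\Delta V+\sqrt\Delta G$, with $G$ independent. Then*
$$\frac1{e'}\ge\frac1e+\Delta,\qquad \frac1{e'}\ge\frac1e+\Delta\frac{\mathbb Es^2-\Delta\,\mathbb Es^3}{e^2}.$$

*Proof.* The conditionally linear estimator gives $e'\le\mathbb E[s/(1+\Delta s)]$. The first bound is Jensen's inequality. The second follows from $e-e'\ge\Delta\mathbb Es^2-\Delta^2\mathbb Es^3$. ∎

The first bound does not need $s$ to be bounded. It gives the monotonicity of $\Phi_\pi$ and $\Phi_F$.

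### 3.2. Conditioned Haar measures

For linearly independent lists of vectors, let $\mathcal H(a_1,\dots,a_k\to b_1,\dots,b_k)$ be the uniform law on the elements of $SO(N)$ that map the Gram–Schmidt frame of the first list to that of the second. We use three facts.

**(H1)** If $E,E'$ are orthonormal $k$-frames with $k<N/2$, some $R\in SO(N)$ satisfies $RE=E'$ and $\|R-I\|_{\mathrm F}\le C\|E-E'\|_{\mathrm F}$, with $C$ absolute. Hence changing the frames by $\kappa$ changes $\mathcal H$ by at most $C\kappa$ in a coupling.

To see this, rotate one span onto the other along the principal angles, and then match the frames within the span. If the second map reverses orientation, it is at distance at least 2 from the identity, and we reflect one more direction.

**(H2)** Suppose that $b_k$ is a linear combination of $b_1,\dots,b_{k-1}$ plus a positive multiple of an independent standard Gaussian vector. Averaging $\mathcal H(a_1,\dots,a_k\to b_1,\dots,b_k)$ over this vector gives $\mathcal H(a_1,\dots,a_{k-1}\to b_1,\dots,b_{k-1})$. Indeed, the last Gram–Schmidt vector is uniform on the sphere orthogonal to its predecessors. The same holds with $a$ and $b$ exchanged.

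**(H3)** If $P$ is the image of Haar measure on $SO(N)$ under a $C$-Lipschitz map, then every law $P'$ satisfies
$$W_1(P',P)\le C'\sqrt{\mathrm{KL}(P'\,|\,P)/N}$$
in the Frobenius metric. This is Gaussian concentration on $SO(N)$ [22, Chapter 5] combined with the Bobkov–Götze theorem [6].

### 3.3. Only the spectral measure matters

Write $Y=U\Lambda U^*$ in class (S) and $Y=U\Lambda R'$ in class (R), with $\Lambda$ diagonal and $U\in SO(N)$. We abbreviate both expressions by $\mathcal Y(U)$. The pair $(\Lambda,x^0)$, where $x^0=U^*\hat v$, is independent of $v$. Given this pair and $v$, we have $U\sim\mathcal H(x^0\to v)$.

From now on we condition on $(\Lambda,x^0)$ and treat it as a deterministic sequence satisfying (1.1). By averaging, we may choose this sequence so that an algorithm satisfying (2.1) still succeeds with probability at least $\varepsilon/2$. It is supplied to the reduction as advice.

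**Lemma 3.2.** *Let $x$ be a random vector, independent of $v$ and the side information, such that $\sum_i\hat x_i^2\delta_{\lambda_i}\to\nu$ in probability. Let $U\sim\mathcal H(x\to v)$. Then $\mathcal Y(U)\approx Y$ in a coupling that preserves $v$ and the side information.*

*Proof.* Fix $\kappa>0$. Cover the diagonal entries of $\Lambda$ by $O(1/\kappa)$ intervals of length at most $\kappa$ whose endpoints carry no limiting mass. Let $P_j$ be the corresponding coordinate projections. Since $|P_j\hat x|-|P_jx^0|\to0$, there is a unit vector $\tilde x$ with $|\tilde x-\hat x|\to0$ and $|P_j\tilde x|=|P_jx^0|$ for all $j$. By (H1) we may assume that $U\sim\mathcal H(\tilde x\to v)$.

Choose $R=\bigoplus_jR_j\in SO(N)$ with $Rx^0=\tilde x$ and each $R_j-I$ of rank at most two. Then $UR\sim\mathcal H(x^0\to v)$. On each block, $\Lambda$ is within $\kappa$ of a scalar in operator norm. Therefore
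$$\|R\Lambda R^*-\Lambda\|_{\mathrm F}^2\le C\kappa^2\cdot\kappa^{-1}.$$

In class (R) the same bound holds for $R\Lambda-\Lambda\tilde R$. Here $\tilde R\in O(n)$ equals $R_j$ on each block, except on the block of singular values near zero, where it is the identity. It is absorbed into $R'$. Finally let $\kappa\to0$ slowly. ∎

### 3.4. Absorbing small errors

If $\|Y-Y'\|_{\mathrm F}\le\kappa$, the likelihood ratio of $Y+\sigma W$ with respect to $Y'+\sigma W$ has second moment at most $e^{\kappa^2N/\sigma^2}$. By Cauchy–Schwarz, for every set $A$,
$$\mathbb P_W(Y'+\sigma W\in A)\ge e^{-\kappa^2N/\sigma^2}\,\mathbb P_W(Y+\sigma W\in A)^2. \tag{3.1}$$
This remains true for randomized tests.

## 4. Simulating the information at the fixed point

In proving Theorem 2.2 we may assume $q_*+\varepsilon\le1$. Choose $\gamma_0$ and $\tau_0$ such that
$$\Phi_\pi(\gamma_0)<\tau_0,\qquad\Phi_F(\tau_0)<\gamma_0,\qquad1-e_\pi(\gamma_0)<q_*+\varepsilon/2. \tag{4.1}$$
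Below, $h$ is a small constant and $L$ a large one.

### 4.1. Two scalar experiments

*Signal side.* Let $y_\gamma=\gamma V+\mathsf B_\gamma$, with $\mathsf B$ a Brownian motion. At time $\gamma$ we know the path up to $\gamma$. If $|y|$ has reached $L$ by then, we are also told $V$, and we say that the path is *absorbed*. Let $e_1(\gamma)$ be the resulting mean square error. Then $e_1\le e_\pi$, and $e_1\to e_\pi$ uniformly on $[0,\gamma_0]$ as $L\to\infty$.

*Spectral side.* Let $F_L=F\wedge L$, viewed as a random variable under $\mu$, and let $X_1=\sqrt{F_L}\,G$. In the Hilbert space $\mathbb R\oplus L^2$ define the unit vector $X=(X_0,X_1)$, where $X_0^2=1-\int F_L\,d\mu$. At time $\tau$ we know the first summand, $F_L$, and the path $y'_t=tX_1+\mathsf B'_t$ for $t\le\tau$. The error is
$$e_2(\tau)=\int\frac{F_L}{1+\tau F_L}\,d\mu,$$
which converges to $e_F$ uniformly on $[0,\tau_0]$ as $L\to\infty$.

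We construct orthonormal sequences $(A_k)$ on the spectral side and $(B_k)$ on the signal side with $\langle X,A_k\rangle=\langle V,B_k\rangle=c_k$. Write
$$X^{(k)}=X-\sum_{j\le k}c_jA_j,\qquad V^{(k)}=V-\sum_{j\le k}c_jB_j.$$
Let $\bar e_k$ be their common squared norm, and let $\Delta_k=1/\bar e_k-1/\bar e_{k-1}$. We start from $\gamma=h$, $\tau=0$ and $\bar e_0=1$.

For odd $k$, let $B_k$ be the normalized conditional expectation of $V^{(k-1)}$ at the current time $\gamma$. Then $\bar e_k=e_1(\gamma)$. Define
$$A_k=\frac{c_k}{\bar e_{k-1}}X^{(k-1)}+\sqrt{\frac{\bar e_k}{\bar e_{k-1}}}\;\frac{\mathsf B'_{\tau+\Delta_k}-\mathsf B'_\tau}{\sqrt{\Delta_k}}. \tag{4.2}$$
Since $\bar e_k=\bar e_{k-1}-c_k^2$, this is a unit vector, orthogonal to the earlier $A_j$, with $\langle X,A_k\rangle=c_k$. It is known at time $\tau+\Delta_k$, because (4.2) can be rewritten as
$$A_k=\frac{c_k}{\bar e_{k-1}}\Bigl[\Bigl(X_0,\frac{y'_{\tau+\Delta_k}-y'_\tau}{\Delta_k}\Bigr)-\sum_{j<k}c_jA_j\Bigr].$$
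We then increase $\tau$ by $(1+h)\Delta_k$. For even $k$ the two sides exchange roles.

By Lemma 3.1, $\Delta_1\ge h$ and $\Delta_{k+1}\ge h\Delta_k$. So no step is degenerate.

**Lemma 4.1 (Strict stability).** *For small $h$ and large $L$, the times converge to limits $\gamma_\infty\le\gamma_0$ and $\tau_\infty\le\tau_0$. Moreover, $\bar e_k\downarrow e=e_1(\gamma_\infty)=e_2(\tau_\infty)$ and $1-e\le q_*+\varepsilon/2$. If $s,s'$ are the conditional variances on the two sides at the limiting times, then*
$$\chi_1\chi_2<1,\qquad\text{where}\quad\chi_1=\frac{\mathbb Es^2}{e^2}-1,\quad\chi_2=\frac{\mathbb Es'^2}{e^2}-1. \tag{4.3}$$

*Proof.* Let $D_1$ and $D_2$ be the sums of the $\Delta_j$ over the odd and even steps so far. Then
$$\tau=(1+h)D_1,\qquad\gamma=h+(1+h)D_2,\qquad1/\bar e_k=1+D_1+D_2.$$
After an odd step,
$$D_1=\bigl[1/e_1(\gamma)-1-\gamma\bigr]+h+hD_2.$$
If $\gamma\le\gamma_0$, the bracket is at most $\Phi_\pi(\gamma_0)+o_L(1)$, so $\tau\le\tau_0$ by (4.1). After an even step, $D_2=[1/e_2(\tau)-1-\tau]+hD_1$, so $\gamma\le\gamma_0$ in the same way. Hence the times converge and $\sum_k\Delta_k<\infty$. The conditional variances converge by martingale convergence, since absorption at the exact time $\gamma_\infty$ has probability zero. The bound on $1-e$ follows from (4.1).

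Between two consecutive steps on one side, its time increases by $(1+h)\Delta_k$. The corresponding increase of the inverse error is $\Delta_k+\Delta_{k+1}$. The second bound of Lemma 3.1 therefore gives
$$\Delta_{k+1}\ge\bigl[(1+h)(1+\chi_i)-1-o(1)\bigr]\Delta_k,$$
where $i$ is the side of step $k+1$. The $\Delta_k$ are positive and summable, so $\prod_{i=1,2}[\chi_i+h(1+\chi_i)]\le1$. This implies (4.3). ∎

### 4.2. Finitely many variances

**Lemma 4.2.** *The signal side can be given one more discrete observation such that the conditional mean is unchanged, the conditional variance takes finitely many values, and (4.3) still holds. The variance vanishes exactly on absorbed paths.*

*Proof.* On a path that is not absorbed, the posterior $\pi_y$ depends only on $y=y_{\gamma_\infty}\in(-L,L)$. Its density with respect to $\pi$ and its variance $s(y)$ are bounded below uniformly in $y$. Since $\pi$ has three support points, there is a quadratic polynomial $f$ with
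$$\int f\,d\pi=\int tf\,d\pi=0,\qquad\int t^2f\,d\pi=1.$$
For small $|a|$, uniformly in $y$, the measure $\pi_y+af\pi$ is a probability measure with the same mean as $\pi_y$ and with variance $s(y)+a$.

Fix a fine grid. Write $\pi_y$ as a mixture of the two such measures whose variances are the grid points adjacent to $s(y)$, and reveal the component. This preserves $\mathbb Es$ and raises $\mathbb Es^2$ by at most the square of the mesh. ∎

Call the grid index $p\ge1$ the *class*, and let $s_p$ be the corresponding variance. Classes of probability zero are discarded, and absorbed paths form class $0$. For a path that is not absorbed, call $\mathsf y=(y_{\gamma_\infty},p)$ its *label*. With $m$ the conditional mean,
$$\zeta=\frac{V-m}{\sqrt{s_p}}\quad\text{is bounded},\qquad\mathbb E[\zeta\mid\mathsf y]=0,\qquad\mathbb E[\zeta^2\mid\mathsf y]=1. \tag{4.4}$$
Given the label, the rest of the path is independent of $V$.

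### 4.3. Assembling the data

Take $N$ independent copies of the signal side. This gives $v$, the side information $y_h$, the vectors $b_k$ formed from the $B_k$, and the residual $r=v-m$. Let $S=\sum_{p\ge1}s_p\Pi_p$, where $\Pi_p$ projects onto the $N_p$ coordinates of class $p$.

On the spectral side, choose numbers $F_i$ in the support of the law of $F_L$ such that the empirical law of $(\lambda_i,F_i)$ converges to that of $(\lambda,F_L(\lambda))$ under $\mu$. Choose a deterministic vector $x_0$ with
$$N^{-1}\sum_ix_0(i)^2\delta_{\lambda_i}\to\nu-F_L\mu.$$
This is possible because $0\le\nu-F_L\mu\le\nu$: take $x_0=\sqrt N f_N(\Lambda)x^0$ for suitable functions $f_N$.

We realize $(X_0,0)$ as $x_0$, and the second summand coordinate by coordinate with independent Gaussians. This gives vectors $x$ and $a_k$. All their random parts are centred Gaussian, so they are asymptotically orthogonal to $x_0$. Thus inner products divided by $N$ converge to their Hilbert space values, and $x$ satisfies the assumption of Lemma 3.2.

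Given the spectral observations up to time $\tau_\infty$, the residual $r'$ of $x$ has law $\mathcal N(0,S')$, where
$$S'=\mathrm{diag}\Bigl(\frac{F_i}{1+\tau_\infty F_i}\Bigr),\qquad c\le S'\le L.$$
Let $P_r$ be the law $\mathcal H(r'\to r)$ averaged over $r'\sim\mathcal N(0,S')$.

**Proposition 4.3.** *Suppose that, given $v$ and all the observations on both sides, $U'$ has law $P_r$. For every $\kappa>0$ one can compute in polynomial time, from $U'$ and the observations, a matrix $Y'$ such that $\|Y'-Y\|_{\mathrm F}\le\kappa$ with probability tending to one, in a coupling that preserves $(v,y_h)$. The same holds if $U'$ is only $\approx$ a matrix with this law.*

*Proof.* Realize $U'\sim\mathcal H(r'\to r)$, with $r'$ independent of $v$ and the observations. Define $x$ as its conditional mean plus $r'$. Then $x$ has the correct joint law with the observations.

Fix $k$. Put $\bar b_j=b_j/\sqrt N$ and $\bar u_j=U'a_j/\sqrt N$, and define
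$$\tilde U=\Bigl(I+\sum_{j\le k}\bigl[\bar b_j\bar u_j^*-\bar u_j\bar b_j^*-\bar b_j\bar b_j^*-\bar u_j\bar u_j^*\bigr]\Bigr)U',\qquad Y'=\mathcal Y(\tilde U).$$
The vectors $\hat r,\bar u_j,\bar b_j$ are asymptotically orthonormal. Indeed, $r$ is asymptotically orthogonal to the $b_j$, and $r'$ to the $a_j$, while $U'$ is uniform apart from its constraint.

So the factor multiplying $U'$ is $\approx$ a rotation that maps the frame of $(r,\bar u_1,\dots,\bar u_k)$ to that of $(r,b_1,\dots,b_k)$. This rotation can be chosen to depend on $U'$ only through $\bar u_1,\dots,\bar u_k$. Hence $\tilde U$ is $\approx$ a matrix with law $\mathcal H(r',a_1,\dots,a_k\to r,b_1,\dots,b_k)$.

Let $x^{(k)},v^{(k)}$ be the realizations of $X^{(k)},V^{(k)}$. Both $|r'-x^{(k)}|^2/N$ and $|r-v^{(k)}|^2/N$ converge to $\bar e_k-e$. The lists $(x,a_1,\dots,a_k)$ and $(v,b_1,\dots,b_k)$ have the same limiting Gram matrix. By (H1) we can therefore couple $\tilde U$ with
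$$U\sim\mathcal H(x,a_1,\dots,a_k\to v,b_1,\dots,b_k)$$
at distance $C\sqrt{\bar e_k-e}+o(1)$, where $C$ does not depend on $k$.

By (4.2), one of the two vectors at each step is a combination of the earlier vectors in its list plus a fresh Gaussian vector. Apply (H2) for $j=k,\dots,1$. It shows that, given $(x,v,y_h)$, the matrix $U$ has law $\mathcal H(x\to v)$. Now use Lemma 3.2 and take $k$ large. For fixed $k$, the map $U'\mapsto Y'$ is Lipschitz, which gives the last claim. ∎

## 5. The Gaussian law of the eigenvector bias

We condition on the classes, whose frequencies converge to positive limits. Let $H$ be Haar distributed in $SO(N)$, and define
$$M=HS'^{-1}H^*,\qquad J=I+S^{1/2}(M-e^{-1})S^{1/2}.$$
The matrix $J$ acts as the identity on class $0$.

**Proposition 5.1.** *There is an event $\mathcal E$, of probability tending to one, on which $c\le J\le C$ and $\operatorname{Tr}\Pi_pJ^{-1}=N_p+o(N)$ for all $p$. Condition $H$ on $\mathcal E$ and, given $H$, let*
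$$r^1\sim\mathcal N(0,\,S^{1/2}J^{-1}S^{1/2}).$$
*Then there is $H'\approx H$ whose conditional law given $r^1$ is $P_{r^1}$.*

We use two results from free probability.

- **Strong asymptotic freeness** [12]. Suppose that two sequences of deterministic real diagonal matrices have convergent empirical laws, and that their spectra converge to the supports of the limits. After conjugating one sequence by a Haar orthogonal matrix, the normalized trace and the norm of every polynomial in the two converge to those of a free pair.
- **Spectral radius** [17, Proposition 4.1]. If $\alpha,\beta$ are free and have trace zero, the spectral radius of $\alpha\beta$ is $\|\alpha\|_2\|\beta\|_2$.

*Proof of Proposition 5.1.* Put $\alpha=S/e-I$ and $\beta=HS'H^*/e-I$. In the limit these are free and centred, with $\|\alpha\|_2^2=\chi_1$ and $\|\beta\|_2^2=\chi_2$. By (4.3) and the two cited results, some fixed power of $\alpha\beta$ has norm bounded away from one. So with probability tending to one,
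$$\|(\alpha\beta)^j\|\le C\vartheta^j\quad\text{for all }j,\qquad\text{with }\vartheta<1. \tag{5.1}$$

Since $eM=(I+\beta)^{-1}$, we have $I+S(M-e^{-1})=(I-\alpha\beta)(I+\beta)^{-1}$. Consequently
$$\mathcal C:=S^{1/2}J^{-1}S^{1/2}=e(I+\beta)(I-\alpha\beta)^{-1}(I+\alpha),\qquad\det J=\frac{\det(I-\alpha\beta)}{\det(I+\beta)}. \tag{5.2}$$

Replace $\alpha$ by $t\alpha$ for $t\in[0,1]$. By (5.1) and (5.2), the symmetric matrix $J$ stays invertible along this path. At $t=0$ it equals $eM>0$, so $J>0$. Clearly $J\le C$. Also $\mathcal C$ is bounded and $s_p\ge c$ for $p\ge1$, so $J^{-1}\le C$.

Expand $(I+\beta)(I-\alpha\beta)^{-1}$ in a series, which converges uniformly by (5.1). Every term other than $I$ is an alternating word ending in $\beta$. By freeness, its product with a function of $\alpha$ has limiting normalized trace zero. Using this and the transposed expansion, we find
$$\operatorname{Tr}\Pi_p\mathcal C=s_pN_p+o(N),\qquad\operatorname{Tr}\mathcal C=eN+o(N),\qquad\operatorname{Tr}M\mathcal C=N+o(N). \tag{5.3}$$
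Similarly,
$$\log\det(I-\alpha\beta)=-\sum_{j\ge1}j^{-1}\operatorname{Tr}(\alpha\beta)^j=o(N).$$
Let $\mathcal E$ be the event that these estimates and (5.1) hold, with errors tending to zero slowly. This proves the first assertion.

Let $\mathsf Q$ be the law of $(r^1,H)$. Let $\mathsf P$ be the law under which $r\sim\mathcal N(0,S)$ and, given $r$, $H\sim P_r$. Under $P_r$, the vector $H^*\hat r$ is the direction of a $\mathcal N(0,S')$ vector. So $P_r$ has density
$$(\det S')^{-1/2}(\hat r^*M\hat r)^{-N/2}$$
with respect to Haar measure. Using (5.2) and $\det(I+\beta)=e^{-N}\det S'$, where $e$ is the constant of Lemma 4.1, we obtain on $\mathcal E$
$$\log\frac{d\mathsf Q}{d\mathsf P}=o(N)+\frac N2\log\Bigl(e\,\frac{r^*Mr}{|r|^2}\Bigr)-\frac12\Bigl(r^*Mr-\frac{|r|^2}e\Bigr).$$
Under $\mathsf Q$, (5.3) gives $r^*Mr/N\to1$ and $|r|^2/N\to e$ in $L^2$. The argument of the logarithm is bounded above and below. Hence $\mathrm{KL}(\mathsf Q\,|\,\mathsf P)=o(N)$. By the chain rule, the same bound holds on average for the conditional laws of $H$ given $r$.

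It remains to check that (H3) applies to $P_r$. For Haar $H$, let $\omega=H^*\hat r$ and $\omega'=S'^{1/2}\omega/|S'^{1/2}\omega|$. Let $R_\omega$ be the planar rotation taking $\omega'$ to $\omega$. Then $HR_\omega\sim P_r$. Since $\langle\omega,\omega'\rangle\ge c$, the map $H\mapsto HR_\omega$ is $C$-Lipschitz. Now (H3) and Jensen's inequality give the required coupling. ∎

## 6. Embedding the single-index samples

### 6.1. The channel

Fix a small $\eta>0$, put $\bar\eta=\sqrt{1-\eta^2}$, and choose $\rho\in(\bar\eta,1)$. Let $(\mathsf y,\zeta)$ be as in (4.4), and set
$$Z=(\bar\eta/\rho)\,\zeta+\sqrt{1-\bar\eta^2/\rho^2}\;G.$$
Since $\zeta$ is bounded, the conditional density $f(\cdot\mid\mathsf y)$ of $Z$ is at most $C_0\varphi$ for some $C_0\ge2$. Here $\varphi$ is the standard normal density.

On input $z$, our channel draws $\mathsf y$ from its marginal law. It outputs $\mathsf y$ with probability $f(z\mid\mathsf y)/(C_0\varphi(z))$, and a blank otherwise. Given a non-blank output, a standard normal input has density $f(\cdot\mid\mathsf y)$, with mean zero and variance one. The same two moments then hold given a blank. So the channel is quiet.

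From $2C_0N$ samples we obtain $N$ non-blank ones with probability tending to one. On an enlarged probability space these satisfy
$$\langle\xi_i,w\rangle=z_i=\bar\eta\zeta_i+\eta G_i. \tag{6.1}$$
The triples $(\mathsf y_i,\zeta_i,G_i)$ are independent copies of $(\mathsf y,\zeta,G)$. The components of the $\xi_i$ orthogonal to $w$ are independent standard Gaussians.

The reduction decides at random, with the correct probability, which of the $N$ coordinates are absorbed, and simulates those completely. To each other coordinate it assigns one sample, and it draws the required values of the path given the label. This realizes the signal side of Section 4.3 with $v_i=m_i+\sqrt{s_p}\,\zeta_i$. The reduction knows the observations but not the $\zeta_i$. It simulates the spectral observations itself.

### 6.2. The rotation

For $p\ge1$, let $\Xi_p$ be the $N_p\times d$ matrix whose rows are the $\xi_i$ of class $p$. Thus $\Xi_pw=z_p$. Draw $H$ conditioned on $\mathcal E$. On the coordinates that are not absorbed, set
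$$\Gamma=\bar\eta^{-2}(J^{-1}-\eta^2).$$
For small $\eta$, Proposition 5.1 gives $2c_0\le\Gamma\le C$ and $\operatorname{Tr}\Pi_p\Gamma=N_p+o(N)$, with $c_0>0$.

Let $K=(\Gamma-c_0)^{1/2}\mathsf G$, where $\mathsf G$ is a standard Gaussian matrix with $d=\lfloor\delta N\rfloor$ columns. Let $K_p$ be its block of class $p$, and let $E_p$ be an orthonormal basis of the range of $K_p$. With independent standard Gaussian $d\times d$ matrices $\mathsf G_p$, define
$$Z_p=E_p^*K_p+\sqrt{c_0}\,\mathsf G_p,\qquad D_p=\Xi_p^*\Xi_p-Z_p^*Z_p.$$
By the usual bounds on Gaussian matrices, with probability tending to one,
$$\|\Xi_p^*\Xi_p-N_p\|+\|Z_p^*Z_p-(1-c_0)N_p\|\le C\sqrt\delta\,N.$$
Fix $\delta$ so small that this forces $D_p>0$, and that $N_p>2d$. Let $E_p'$ be a uniformly random orthonormal $d$-frame orthogonal to $E_p$, and put
$$\Xi_p^0=E_pZ_p+E_p'D_p^{1/2}.$$

By construction, $\Xi_p^0$ and $\Xi_p$ have exactly the same Gram matrix. Choose $O_p$ uniformly in $SO(N_p)$ subject to $O_p\Xi_p^0=\Xi_p$. On class $0$, let $O_0$ be Haar distributed. Set
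$$O=\bigoplus_pO_p,\qquad U'=OH.$$

**Proposition 6.1.** *Given $w$, $v$ and the observations, $U'$ is $\approx$ a matrix with law $P_r$.*

*Proof.* We condition on these data, and may assume that $|\zeta_p|^2/N_p\to1$ for each $p\ge1$. Put $r^0=O^*r$.

*(a) The law of $(H,r^0)$.* Write $\zeta_p=\bar\eta z_p+\eta\omega_p$, where $\omega_i=\eta\zeta_i-\bar\eta G_i$. The Gram matrix of $(z_p,\omega_p)$, divided by $N_p$, tends to the identity. We treat the two terms separately.

For the first term,
$$O_p^*z_p=\Xi_p^0w=K_pw+\sqrt{c_0}\,E_p\mathsf G_pw+E_p'D_p^{1/2}w.$$
The last vector is uniform on a sphere in the orthogonal complement of $E_p$. Its squared radius is
$$|z_p|^2-|Z_pw|^2=N_p-(1-c_0)N_p-c_0d+o(N)=c_0(N_p-d)+o(N).$$
Hence $O_p^*z_p\approx K_pw+\sqrt{c_0}\,g_p$, where the $g_p$ are standard Gaussian vectors independent of $(H,K)$.

For the second term, note that given $(z_p,\omega_p)$, the law of $\Xi_p$ is invariant under rotations fixing $z_p$. Such a rotation leaves $H$ and $\Xi_p^0$ unchanged, and multiplies $O_p$ from the left. So we may replace $\omega_p$ by its image under an independent uniform rotation fixing $z_p$, without changing the joint law of $(H,\Xi_p^0,O_p^*\omega_p)_p$. This image is $\approx$ an independent standard Gaussian vector. Therefore $O_p^*\omega_p\approx g_p'$, with $g'$ standard Gaussian and independent of $(H,K,g)$.

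Altogether,
$$O^*\zeta\approx\bar\eta\,(Kw+\sqrt{c_0}\,g)+\eta g'.$$
Given $H$, the right-hand side is Gaussian with covariance $\bar\eta^2\Gamma+\eta^2=J^{-1}$. Since $O$ commutes with $S$, we get $r^0\approx r^1$ with $r^1$ as in Proposition 5.1. Let $H'$ be the matrix provided by that proposition.

*(b) Transfer to $r$.* By (6.1), the law of $(\Xi_p)_p$ is invariant under block rotations fixing $r$. These leave $(H,r^0)$ unchanged. Thus, given $(H,r^0)$, the matrix $O$ is uniform among the block rotations taking $r^0$ to $r$. We choose $(H',r^1)$ conditionally independent of $O$ given $(H,r^0)$.

By (H1) there is a block rotation $R\approx I$, determined by $(r^0,r^1)$, that takes the direction of $r_p^1$ to that of $r_p^0$ for each $p\ge1$. Let $\tilde r_p=r_p\,|r_p^1|/|r_p|$, so that $\tilde r\approx r$. Given $(H,r^0,H',r^1)$, the matrix $OR$ is uniform among the block rotations taking $r^1$ to $\tilde r$. In particular, it is conditionally independent of $H'$ given $r^1$.

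It follows that, given $r^1$, the matrix $ORH'$ has law $P_{\tilde r}$. Finally, $U'=OH\approx ORH'$, and (H1) couples $P_{\tilde r}$ with $P_r$ at distance $o(1)$. ∎

### 6.3. Proof of Theorem 2.2

The constants $h,L,\eta,\rho,\delta$ and the channel depend only on the model and on $\varepsilon$. They are fixed before the accuracy $\kappa$ is chosen. By Propositions 6.1 and 4.3, the reduction computes $(Y',y_h)$ such that $\|Y'-Y\|_{\mathrm F}\le\kappa$ with probability tending to one.

With probability at least $\varepsilon/4$ over $(Y,v,y_h)$, the given algorithm succeeds with conditional probability at least $\varepsilon/4$. Run it on $(Y'+\sigma W,y_h)$ for $\lceil e^{2\kappa^2N/\sigma^2}\rceil$ independent choices of $W$. By (3.1), with probability at least $\varepsilon/5$ one of the outputs satisfies $\langle u,v\rangle^2\ge(q_*+\varepsilon)N$.

Since $|m|^2/N\to1-e\le q_*+\varepsilon/2$, this output has $|\langle u,r\rangle|\ge\varepsilon\sqrt N/5$. Define
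$$u'=\sum_{p\ge1}\sqrt{s_p}\;\Xi_p^*u_p\in\mathbb R^d.$$
Then $|u'|\le C\sqrt N$. By (6.1), for $\eta$ small enough,
$$|\langle u',w\rangle|\ge\bar\eta\,|\langle u,r\rangle|-C\eta\sqrt N\ge\varepsilon\sqrt N/10.$$
After normalization we have a list of unit vectors, one of which has overlap at least $\varepsilon/C$ with $w$.

We select from the list using fresh samples. The density $f(\cdot\mid\mathsf y)$ is not standard normal, since its tails are lighter. So for some normalized Hermite polynomial $h_j$ with $j\ge3$, the bounded function $\psi(\mathsf y)=\mathbb E[h_j(Z)\mid\mathsf y]$ is nonzero. For a unit vector $\hat w$, the statistic $\psi(\mathsf y)h_j(\langle\xi,\hat w\rangle)$ has bounded variance and mean $(\rho\langle\hat w,w\rangle)^j\,\mathbb E\psi^2$.

The median of means over $CN$ fresh samples estimates this mean to any prescribed constant accuracy, with failure probability $e^{-N}$. We may assume that the list has at most $e^{N/2}$ elements, so all estimates are accurate simultaneously. The candidate with the largest estimate in absolute value then has overlap at least some $\varepsilon'>0$ independent of $\kappa$. Choosing $\kappa$ with $3\kappa^2/\sigma^2<\min(c,1/2)$ gives the claimed running time. ∎

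## 7. Attainability: proof of Theorem 2.4

We run the construction of Section 4.1 with three changes.

- There is no absorption.
- The times increase by $\Delta_k$ instead of $(1+h)\Delta_k$.
- The spectral side uses the true vector $x=\sqrt N\,x^0$.

The spectral Hilbert space now consists of pairs $(f,Z)$. Here $f\in L^2(\nu)$, and $Z$ is a linear combination of Gaussians whose coefficients are continuous functions of $\lambda\sim\mu$. For continuous $f$, such a pair is realized as the vector with entries $f(\lambda_i)x_i+Z_i$. We take $X=(1,0)$ and $y'_\tau=\tau X+\mathsf B'_\tau$.

At an even step, we obtain $A_k$ by orthonormalizing $f(\lambda)y'_\tau/\tau$ against the earlier $A_j$, for a continuous function $f$. Then
$$\bar e_k\le\int(1-f)^2d\nu+\tau^{-1}\int f^2d\mu.$$
The infimum of the right-hand side is $e_F(\tau)$. It is approached by taking $f$ close to $\tau F/(1+\tau F)$ with respect to $\mu$, and close to $1$ with respect to $\nu_s$. Choose $f$ so that $1/\bar e_k\ge1/e_F(\tau)-h/2$. Steps with $c_k=0$ are omitted.

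The bookkeeping of Lemma 4.1 now gives $\tau=\Phi_\pi(\gamma)+h$ after an odd step. After the next even step,
$$\gamma_{\rm new}\ge\Phi_F(\Phi_\pi(\gamma))+h/2.$$
As long as $\gamma<\gamma_*$, this is at least $\gamma+h/2$. So after a bounded number of steps, $1-e_\pi(\gamma)\ge q_*-\varepsilon/2$.

By (H2), a matrix $U\sim\mathcal H(x,a_1,\dots,a_k\to v,b_1,\dots,b_k)$ has the true conditional law of the eigenvectors. It satisfies $Ua_j\approx b_j$. The realizations of $y'_\tau$ and $y_\gamma$ are linear combinations of the earlier $a_j$, and of $y_h$ and the earlier $b_j$, respectively. Hence:

- for even $k$, $b_k$ is $\approx$ a linear combination of the earlier $b_j$ and of $f(Q)$ applied to them;
- for odd $k$, $b_k$ is a linear combination of the earlier $b_j$ and of $\mathbb E[V\mid y_\gamma]$, a Lipschitz function applied entrywise.

This is a polynomial-time algorithm. Its final normalized posterior mean has squared overlap $(1-e_\pi(\gamma)+o(1))N$ with $v$. Replacing $Y$ by $Y+\sigma W$ changes each $f(Q)$ in operator norm by a quantity that vanishes as $\sigma\to0$. This proves the theorem. ∎

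## 8. Sample covariance matrices: proof of Theorem 2.5

The matrix $Y$ is of class (R) by Gaussian invariance. By [1, 25], the measures in (1.1) converge, and
$$\int\frac{d\mu}{\lambda-z}=-\frac1z\int\frac{d\mu_\Sigma(t)}{1+t\mathfrak m},\qquad\int\frac{d\nu}{\lambda-z}=-\frac1z\int\frac{d\nu_\Sigma(t)}{1+t\mathfrak m}.$$
Here $\mathfrak m=\mathfrak m(z)$ is the solution in the upper half-plane of
$$z=-\frac1{\mathfrak m}+\phi\int\frac{t\,d\mu_\Sigma(t)}{1+t\mathfrak m}. \tag{8.1}$$

By [26], $\mathfrak m$ extends continuously to $(0,\infty)$, where $\mu$ has a density. This density is positive exactly where $\operatorname{Im}\mathfrak m>0$, and there $\mathfrak m$ is the only solution of (8.1) in the upper half-plane. Taking imaginary parts, at such points
$$F=\frac{\int t\,|1+t\mathfrak m|^{-2}d\nu_\Sigma}{\int t\,|1+t\mathfrak m|^{-2}d\mu_\Sigma},\qquad\phi|\mathfrak m|^2\int\frac{t^2\,d\mu_\Sigma}{|1+t\mathfrak m|^2}=1. \tag{8.2}$$
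The second identity shows that $|\mathfrak m|\ge c$ and that the denominator of $F$ is at most $C|\mathfrak m|^{-2}$. The numerator is at least $c(1+|\mathfrak m|)^{-2}$. Hence $F\ge c$.

If $\phi>1$, both measures also have an atom at zero. The masses are $\int(1+t\mathfrak m_0)^{-1}d\mu_\Sigma$ and $\int(1+t\mathfrak m_0)^{-1}d\nu_\Sigma$, where $\mathfrak m_0>0$ solves (8.1) at $z=0$. Both are positive, so (1.1) holds and Theorem 2.4 applies.

For the lower bound, let $Y_s$ be the model with population covariance $\Sigma-sI$, for small $s>0$. Given $\Sigma$, the matrix $Y$ has the law of $Y_s+\sqrt{sN/n}\,W$. An algorithm for $Y$ is therefore an algorithm for $Y_s+\sigma W$ with any fixed $\sigma<\sqrt{s\phi}$, since it can add the remaining noise itself. By Theorem 2.3, it suffices to show that $\limsup_{s\to0}q_*(s)\le q_*$.

At a point where $\operatorname{Im}\mathfrak m>0$, the derivative of (8.1) in $\mathfrak m$ does not vanish. Otherwise (8.2) would force $\bigl(t\mathfrak m/(1+t\mathfrak m)\bigr)^2$ to be positive for $\mu_\Sigma$-almost every $t$, and then $\mathfrak m$ would be real. By the implicit function theorem and uniqueness, $\mathfrak m_s\to\mathfrak m$ at every such point. So the density of $\mu_s$ and the function $F_s$ converge there. The atoms at zero converge as well.

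Fatou's lemma now gives $\liminf_{s\to0}e_{F_s}(\tau)\ge e_F(\tau)$ for every $\tau\ge0$. Thus a strict inequality $\Phi_F(\Phi_\pi(\gamma))<\gamma$ persists for small $s$. It follows that $\limsup_{s\to0}\gamma_*(s)\le\gamma_*$, which completes the proof. ∎

## References

1. Z. D. Bai, B. Q. Miao, G. M. Pan, On asymptotics of eigenvectors of large sample covariance matrix, *Ann. Probab.* 35 (2007).
2. J. Baik, G. Ben Arous, S. Péché, Phase transition of the largest eigenvalue for nonnull complex sample covariance matrices, *Ann. Probab.* 33 (2005).
3. A. Bandeira, D. Kunisky, A. Wein, Computational hardness of certifying bounds on constrained PCA problems, *ITCS* 2020.
4. J. Barbier, F. Camilli, M. Mondelli, M. Sáenz, Bayes-optimal limits in structured PCA, and how to reach them, arXiv:2210.01237.
5. Q. Berthet, P. Rigollet, Complexity theoretic lower bounds for sparse principal component detection, *COLT* 2013.
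6. S. Bobkov, F. Götze, Exponential integrability and transportation cost related to logarithmic Sobolev inequalities, *J. Funct. Anal.* 163 (1999).
7. A. Bloemendal, A. Knowles, H.-T. Yau, J. Yin, On the principal components of sample covariance matrices, *Probab. Theory Related Fields* 164 (2016).
8. E. Bolthausen, An iterative construction of solutions of the TAP equations for the Sherrington–Kirkpatrick model, *Comm. Math. Phys.* 325 (2014).
9. M. Brennan, G. Bresler, Optimal average-case reductions to sparse PCA, *COLT* 2019.
10. M. Celentano, A. Montanari, Y. Wu, The estimation error of general first order methods, *COLT* 2020.
11. H. Chen, S. Liu, J. Ma, Orthogonal approximate message passing algorithms for rectangular spiked matrix models with rotationally invariant noise, arXiv:2602.03283.
12. B. Collins, C. Male, The strong asymptotic freeness of Haar and deterministic matrices, *Ann. Sci. Éc. Norm. Supér.* 47 (2014).
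13. A. Damian, L. Pillaud-Vivien, J. D. Lee, J. Bruna, Computational-statistical gaps in Gaussian single-index models, arXiv:2403.05529.
14. Y. Ding, D. Kunisky, A. Wein, A. Bandeira, Subexponential-time algorithms for sparse PCA, arXiv:1907.11635.
15. R. Dudeja, S. Liu, J. Ma, Optimality of approximate message passing algorithms for spiked matrix models with rotationally invariant noise, arXiv:2405.18081.
16. D. Fu, C. Jones, Y. Sohn, A. Wein, Degree-$o(n)$ optimality of approximate message passing, arXiv:2611.35830.
17. U. Haagerup, F. Larsen, Brown's spectral distribution measure for $R$-diagonal elements in finite von Neumann algebras, *J. Funct. Anal.* 176 (2000).
18. I. Johnstone, On the distribution of the largest eigenvalue in principal components analysis, *Ann. Statist.* 29 (2001).
19. F. Benaych-Georges, R. R. Nadakuditi, The eigenvalues and eigenvectors of finite, low rank perturbations of large random matrices, *Adv. Math.* 227 (2011).
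20. T. Lesieur, F. Krzakala, L. Zdeborová, Phase transitions in sparse PCA, *ISIT* 2015.
21. Z. Li, Almost sharp equivalence between approximate message passing and low-degree polynomials, arXiv:2609.06988.
22. E. Meckes, *The Random Matrix Theory of the Classical Compact Groups*, Cambridge University Press, 2019.
23. A. Montanari, A. Wein, Equivalence of approximate message passing and low-degree polynomials in rank-one matrix estimation, arXiv:2212.06996.
24. S. Rangan, P. Schniter, A. Fletcher, Vector approximate message passing, *IEEE Trans. Inform. Theory* 65 (2019).
25. J. Silverstein, Strong convergence of the empirical distribution of eigenvalues of large dimensional random matrices, *J. Multivariate Anal.* 55 (1995).
26. J. Silverstein, S.-I. Choi, Analysis of the limiting spectral distribution of large dimensional random matrices, *J. Multivariate Anal.* 54 (1995).
27. E. Troiani, Y. Dandi, L. Defilippis, L. Zdeborová, B. Loureiro, F. Krzakala, Fundamental computational limits of weak learnability in high-dimensional multi-index models, arXiv:2405.15480.
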